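\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\TV{\hbox{\rm Tot.Var.}}
\def\R{\mathbb{R}}
\def\K{{\cal K}}
\def\G{{\cal G}}
\def\F{{\cal F}}
\def\ve{\varepsilon}
\def\v{\vskip 1em}
\def\endproof{\hfill$\Box$\goodbreak}

\begin{document}
\title{\bf Repeated reflections and BV blow-up for the p-system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider large BV solutions of the p-system, with a general convex pressure law and with values in a compact set away from vacuum. There are two results. (I) The total variation is bounded by its initial value, times a factor computed from the strengths of the shocks at which a broken characteristic is reflected. In particular, if the shocks of one family stay below a fixed threshold, the total variation is bounded uniformly in time, whatever the number and size of the shocks of the other family. (II) Every neighborhood of a blow-up point contains broken characteristics which bounce arbitrarily many times between large 1-shocks and large 2-shocks. This strengthens the necessary condition for blow-up found by Bressan, Chen and Zhang.
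\end{abstract}

\section{Introduction}

It is not known whether solutions of the p-system
\begin{equation}\label{ps}
v_t-u_x=0,\qquad u_t+p(v)_x=0
\end{equation}
with large BV data keep a bounded total variation, even when the density $1/v$ stays away from zero. Here $v>0$ is the specific volume and $u$ is the velocity. Throughout the paper the pressure is a smooth function with
\begin{equation}\label{pp}
p'(v)<0,\qquad p''(v)>0.
\end{equation}

Global BV bounds are available in three main situations.

{\bf (I)} The total variation of the data is small \cite{G}, or the oscillation is small \cite{GL}.

{\bf (II)} The shock curves have a special geometry, as for isothermal gas \cite{N,Ba}, or are close enough to having it, relative to the size of the data \cite{NS,DP1,DP2,F}.

{\bf (III)} The data are a small BV perturbation of large Riemann data \cite{Sc,BC,Lw}.

In the opposite direction, the total variation can blow up for some $3\times3$ systems \cite{J,BJ}. For (\ref{ps}) it can become arbitrarily large along approximate solutions having exact wave strengths and incorrect wave speeds \cite{BCZ1,BCZZ,BCZ}; see also \cite{CJ}. The solutions with BV blow-up obtained in \cite{K} by convex integration are of a different nature and will not be considered here.

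The closest earlier work is by Bressan, Chen and Zhang \cite{BCZ}. For $p=Av^{-\gamma}$, $\gamma>1$, and for bounded solutions with uniformly positive density, they prove that blow-up in finite time requires infinitely many large shocks near some point of the $t$-$x$ plane. To our knowledge this is the best necessary condition available. It puts no restriction on the families or the relative positions of these shocks. One is thus led to ask:

{\bf (Q)} {\it How must the large shocks be arranged in order to produce a growth of the total variation? Can this growth be estimated in terms of them?}

\v
Our answer rests on two facts. A small wave absorbed by a shock of its own family, of strength $\sigma$, generates a reflected wave of relative size $O(\sigma^2)$. A small wave crossing a shock of the other family may be amplified, but the Riemann invariant that it carries then drops by a comparable amount. Since this invariant is bounded, so is the total amplification between two reflections. We shall prove that, correspondingly,
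\begin{equation}\label{intro}
\TV\{U(t)\}~\le~C_0\cdot\sup\prod_k\Big(\frac{\sigma_k}{\delta_0}\Big)^2\cdot\TV\{U(0)\}.
\end{equation}
The supremum ranges over broken characteristics reflected alternately by 1-shocks and 2-shocks, whose strengths are denoted by $\sigma_k$. The constants depend only on $p$ and on a compact set containing the values of $U$. Compared with \cite{BCZ}, this gives the following improvements.
\begin{itemize}
\item Blow-up requires large shocks of {\it both} families. If the shocks of one family are weak, then $\TV\{U(t)\}\le C\,\TV\{U(0)\}$ for all $t$. The other family may contain infinitely many large shocks.
\item Near a blow-up point the large shocks must be linked by characteristics, in arbitrarily long sequences of reflections. For instance, infinitely many large shocks, with all the 2-shocks to the left of the point and all the 1-shocks to its right, cannot cause blow-up.
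\item The results hold for every pressure satisfying (\ref{pp}), and the proof needs no decay estimate for rarefactions.
\end{itemize}
The theorem in \cite{BCZ} is recovered in Remark~\ref{rem:BCZ}. As in that paper, we work with limits of front tracking approximations and assume a positive lower bound on the density. Whether blow-up can actually occur is not decided here.

Several ingredients of the proof are classical. Functionals which count only shocks go back to Nishida \cite{N} and Bakhvalov \cite{Ba}. The exponential change of Riemann invariants is due to DiPerna \cite{DP1,DP2}; see also \cite{F}. Weights compensating for reflections at finitely many large shocks appear in \cite{Sc,BC,Lw,BCZ}. We add two devices. The first is a truncation of the shock curves, which yields a triangle inequality on an arbitrary compact set of states. The second is a pair of weights depending on $(t,x)$, obtained by maximizing over all future reflections.

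Section~2 introduces the truncated shock curves, and Section~3 proves the triangle inequality. The main results are stated in Section~4. The weights are constructed in Section~5, and the proofs are completed in Section~6.

\section{Elementary waves and truncated shock curves}

Set $h(v)\doteq\int_v^1\sqrt{-p'(s)}\,ds$. We write states as $U=(h,u)$ and regard the sound speed $c=\sqrt{-p'}$ as a function of $h$. By (\ref{pp}), $c'(h)>0$. The characteristic speeds and the Riemann invariants are
$$\lambda_1=-c(h),\qquad\lambda_2=c(h),\qquad z\doteq h-u,\qquad w\doteq h+u.$$
The {\it strength} of a wave is the absolute value of the jump in $h$. The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two families, as well as $z$ and $w$. We refer to it as the {\it symmetry}.

Fix a compact set $\K$ of states with $0<v<\infty$, and a compact neighborhood $\K_0$ of $\K$ with the same property. Outside an interval containing the $h$-components of all states in $\K_0$, we redefine $c$ so that it is smooth on $\R$, with $c>0$ and $c'>0$. This does not affect waves with values in $\K_0$.

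\subsection{Shock curves}

Consider a shock, and call $h$ and $k>h$ the values of the first component ahead of it and behind it. By the Rankine--Hugoniot equations, the drop in $u$ from left to right is $\sqrt{PV}$ and the absolute value of the speed is $\lambda=\sqrt{P/V}$, where
$$P=\int_h^k c(s)\,ds,\qquad V=\int_h^k\frac{ds}{c(s)}.$$
A differentiation gives
\begin{equation}\label{m}
m(h,k)~\doteq~\partial_k\sqrt{PV}-1~=~\frac{(c(k)-\lambda)^2}{2\lambda\, c(k)}.
\end{equation}
Since $\lambda^2$ is the average of $c^2$ on $[h,k]$ with respect to $ds/c(s)$, we have $\lambda<c(k)$, and $\lambda$ increases with $h$. Hence $m$ decreases with $h$. Moreover $\lambda$ is smooth up to the diagonal $h=k$, where $c(k)-\lambda=\frac12c'(h)(k-h)+O((k-h)^2)$. Therefore
\begin{equation}\label{mu}
m(h,k)=(k-h)^2\mu(h,k),
\end{equation}
with $\mu$ smooth and strictly positive on $\{h\le k\}$.

For $\delta>0$ define
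\begin{equation}\label{E}
E_\delta(h,k)\doteq\int_h^k m\big(\max\{h,s-\delta\},s\big)\,ds\quad\hbox{if }k>h,\qquad E_\delta(h,k)\doteq0\quad\hbox{if }k\le h,
\end{equation}
and $J_\delta(h,k)\doteq k-h+E_\delta(h,k)$. Thus $J_\delta$ is the exact drop in $u$ across a rarefaction ($k\le h$), and across a shock of strength at most $\delta$.

\begin{lemma}\label{lE}
The function $E_\delta$ is continuously differentiable, increasing in $k$ and decreasing in $h$ (in the weak sense). It satisfies
\begin{equation}\label{sup}
E_\delta(h,k')\ge E_\delta(h,k)+E_\delta(k,k')\qquad\hbox{for }h\le k\le k'.
\end{equation}
If the arguments of $E_\delta$ range in a bounded set and $\ell,\ell'>0$, the following estimates hold, with $C$ independent of $\delta,\delta'$:
\begin{align}
&|\partial_hE_\delta|+|\partial_kE_\delta|\le C\min\{1,\delta^2\},\label{E1}\\
&|E_\delta(h',h'+\ell)-E_\delta(h,h+\ell)|\le C\ell\,|h'-h|,\label{E2}\\
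&E_\delta(h',h'+\ell')\ge e^{-C|h'-h|}\big(\min\{1,\ell'/\ell\}\big)^C E_\delta(h,h+\ell),\label{E3}\\
&|E_\delta(h,k)-E_{\delta'}(h,k)|\le C|\delta-\delta'|\,|k-h|.\label{E4}
\end{align}
\end{lemma}

{\bf Proof.} The monotonicity and (\ref{sup}) hold because the integrand in (\ref{E}) is nonnegative and does not increase with $h$. Writing $r_\delta=\min\{r,\delta\}$, by (\ref{mu}) we have
$$\Theta(h,\ell)~\doteq~E_\delta(h,h+\ell)~=~\int_0^\ell r_\delta^2\,\mu(h+r-r_\delta,\,h+r)\,dr.$$
This formula shows that $E_\delta$ is $C^1$ and that
$$C^{-1}\ell\,\ell_\delta^2\le\Theta\le C\ell\,\ell_\delta^2,\qquad 0\le\partial_\ell\Theta\le C\ell_\delta^2,\qquad|\partial_h\Theta|\le C\Theta.$$
This gives (\ref{E1}) and (\ref{E2}). It also shows that $\ln\Theta$ is a Lipschitz function of $(h,\ln\ell)$, increasing in $\ell$, whence (\ref{E3}). Finally, the integrand is Lipschitz in $\delta$, which gives (\ref{E4}).\endproof

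\subsection{The truncated Riemann problem}

Fix $\delta_1,\delta_2>0$ and abbreviate $E_i=E_{\delta_i}$, $J_i=J_{\delta_i}$. We say that a left state $U_l$ and a right state $U_r$ are joined by
\begin{align*}
&\hbox{a (truncated) 1-wave if}\quad u_l-u_r=J_1(h_l,h_r),\\
&\hbox{a (truncated) 2-wave if}\quad u_l-u_r=J_2(h_r,h_l).
\end{align*}
The wave is called a shock if the second argument of $J_i$ exceeds the first, and a rarefaction otherwise. In terms of Riemann invariants,
\begin{equation}\label{zw}
\begin{array}{lll}
\hbox{1-wave:}& z_r-z_l=2(h_r-h_l)+E_1(h_l,h_r),& w_l-w_r=E_1(h_l,h_r),\\[1mm]
\hbox{2-wave:}& w_l-w_r=2(h_l-h_r)+E_2(h_r,h_l),& z_r-z_l=E_2(h_r,h_l).
\end{array}
\end{equation}
Given any $U_l,U_r$, there is a unique {\it middle state} $U_m$ such that $U_l,U_m$ are joined by a 1-wave and $U_m,U_r$ by a 2-wave. Indeed, $h_m$ is determined by
\begin{equation}\label{RP}
J_1(h_l,h_m)+J_2(h_r,h_m)=u_l-u_r,
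\end{equation}
and the left side has derivative $\ge2$ with respect to $h_m$. Evaluating it at $h_l$ we see that, on bounded sets and uniformly in $\delta_1,\delta_2$,
\begin{equation}\label{mid}
|U_m-U_l|+|U_m-U_r|\le C|U_r-U_l|.
\end{equation}
If the exact solution of a Riemann problem has no $i$-shock stronger than $\delta_i$, for $i=1,2$, then by uniqueness it coincides with the truncated solution.

\section{A weighted distance between states}

Let $\kappa,\theta>0$ be two constants, to be chosen below. To a pair of weights $\omega=(\omega_1,\omega_2)\in[1,\infty[^2$ we associate the truncation levels
\begin{equation}\label{del}
\delta_1(\omega)\doteq\theta\sqrt{\omega_1/\omega_2},\qquad\delta_2(\omega)\doteq\theta\sqrt{\omega_2/\omega_1}.
\end{equation}
Calling $U_m$ the corresponding middle state, we set
\begin{equation}\label{d}
d_\omega(U_l,U_r)~\doteq~\omega_1\big[e^{\kappa z_m}-e^{\kappa z_l}\big]_++\omega_2\big[e^{\kappa w_m}-e^{\kappa w_r}\big]_+.
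\end{equation}
By (\ref{zw}), the $i$-th term is positive exactly when the $i$-wave is a shock. The subscript $\omega$ will often be omitted.

By (\ref{mid}) there is a ball $\K_1$, centered at the origin, containing $\K_0$ and all middle states for data in $\K_0$. In the next two lemmas the three given states lie in $\K_1$. All auxiliary states then lie in a bounded set ${\cal B}$, independent of $\kappa,\theta,\omega$, on which we apply Lemma~\ref{lE}.

\subsection{Waves of different families}

\begin{lemma}\label{lcross}
There is $\kappa>0$, depending only on $p$ and $\K$, such that the following holds for all $\theta$ and $\omega$. If $U_l,U_o$ are joined by a 2-wave and $U_o,U_r$ by a 1-wave, then
\begin{equation}\label{tri}
d(U_l,U_r)\le d(U_l,U_o)+d(U_o,U_r).
\end{equation}
\end{lemma}

{\bf Proof.} Set $\alpha=h_l-h_o$ and $\beta=h_r-h_o$. The value $h_m$ is the zero of
$$G(h)\doteq J_1(h_l,h)+J_2(h_r,h)-J_1(h_o,h_r)-J_2(h_o,h_l),$$
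and $2\le G'\le C$.

CASE 1: $\alpha\le0$. Then $J_1(h_l,h_r)\ge J_1(h_o,h_r)$ and $J_2(h_o,h_l)\le0$. Hence $G(h_r)\ge0$ and $h_m\le h_r$. Both the incoming and the outgoing 2-wave are rarefactions, so that $z_l=z_o$ and $z_m=z_r$. Thus $d(U_l,U_r)=d(U_o,U_r)$. The case $\beta\le0$ is symmetric.

CASE 2: $\alpha,\beta>0$. Set $\alpha'=h_m-h_r$. Since $G(h_r)\le-\alpha$, we have $\alpha'\ge\alpha/C$. On the other hand, (\ref{E2}) yields
$$|G(h_r+\alpha)|\le|E_1(h_l,h_l+\beta)-E_1(h_o,h_o+\beta)|+|E_2(h_r,h_r+\alpha)-E_2(h_o,h_o+\alpha)|\le C\alpha\beta,$$
hence $|\alpha'-\alpha|\le C\alpha\beta$. Together, these bounds imply
$$\alpha'/\alpha~\ge~\max\{1/C,\,1-C\beta\}~\ge~e^{-C'\beta}.$$
Consider the jumps in $z$ across the two 2-shocks:
$$E\doteq E_2(h_o,h_l)=z_o-z_l,\qquad E'\doteq E_2(h_r,h_m)=z_r-z_m.$$
By (\ref{E3}) we have $E'\ge e^{-\kappa\beta}E$, provided that $\kappa$ is large enough. Since $z_r-z_o\ge\beta$, it follows that $E'\ge\rho E$ with $\rho\doteq e^{-\kappa(z_r-z_o)}\le1$. By concavity,
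$$1-e^{-\kappa E'}~\ge~1-e^{-\kappa\rho E}~\ge~\rho\,(1-e^{-\kappa E}).$$
Multiplying by $e^{\kappa z_r}$ and rearranging, we find
$$e^{\kappa z_m}-e^{\kappa z_l}~\le~e^{\kappa z_r}-e^{\kappa z_o}.$$
By symmetry, $e^{\kappa w_m}-e^{\kappa w_r}\le e^{\kappa w_l}-e^{\kappa w_o}$. These two inequalities give (\ref{tri}).\endproof

\subsection{Waves of the same family}

The constant $\kappa$ is now fixed. By (\ref{del}) we have $\omega_2\delta_1^2=\theta^2\omega_1$ and $\omega_1\delta_2^2=\theta^2\omega_2$. In view of (\ref{E1}), we can fix $\theta>0$, depending only on $p$ and $\K$, so small that
\begin{equation}\label{small}
\omega_2e^{\kappa w}\big(|\partial_hE_1|+|\partial_kE_1|\big)\le\omega_1e^{\kappa z},\qquad
\omega_1e^{\kappa z}\big(|\partial_hE_2|+|\partial_kE_2|\big)\le\omega_2e^{\kappa w}
\end{equation}
for every $\omega$. Here $z$, $w$ and the arguments of $E_i$ may come from arbitrary, unrelated states in ${\cal B}$.

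\begin{lemma}\label{lsame}
The inequality (\ref{tri}) holds whenever $U_o,U_r$ are joined by a 2-wave, with $U_l$ arbitrary. It also holds whenever $U_l,U_o$ are joined by a 1-wave, with $U_r$ arbitrary.
\end{lemma}

{\bf Proof.} By symmetry, it is enough to prove the first statement.

CASE 1: The 2-wave is a rarefaction. Let $U_r(s)=(h_o+s,u_o+s)$, $0\le s\le h_r-h_o$. We claim that the Lipschitz function $s\mapsto d(U_l,U_r(s))$ does not increase. Differentiating (\ref{RP}) we get
$$\dot h_m=\frac{-\partial_hE_2}{2+\partial_kE_1+\partial_kE_2}\ge0,\qquad\dot z_m=(2+\partial_kE_1)\dot h_m,\qquad\dot w_m=-\partial_kE_1\,\dot h_m\le0.$$
On the set where $h_m(s)\le h_r(s)$ we have $\dot h_m=0$, and the second term in (\ref{d}) vanishes. Hence the derivative of $d$ is zero a.e.\ on this set. Elsewhere, since $\dot w_r=2$, by (\ref{small}) the derivative is at most
$$\kappa\big(\omega_1e^{\kappa z_m}|\partial_hE_2|-2\omega_2e^{\kappa w_r}\big)\le0.$$

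CASE 2: The 2-wave is a shock, so that $h_o>h_r$. In the $h$-$u$ plane, consider the graphs of
$$f(h)=u_l-J_1(h_l,h),\qquad g_o(h)=u_o+J_2(h_o,h),\qquad g_r(h)=u_r+J_2(h_r,h).$$
The first function is decreasing and the other two are increasing. The middle state $U_n$ for the data $(U_l,U_o)$ is the intersection of $f$ with $g_o$, while $U_m$ is the intersection of $f$ with $g_r$. The difference
$$g_r(h)-g_o(h)=E_2(h_r,h)-E_2(h_r,h_o)-E_2(h_o,h)$$
is $\le0$ for $h\le h_o$, and is $\ge0$ for $h\ge h_o$ by (\ref{sup}). Hence $h_m$ lies between $h_o$ and $h_n$. Define
$$\varphi(U)\doteq\omega_1\big[e^{\kappa z}-e^{\kappa z_l}\big]_++\omega_2e^{\kappa w},\qquad
\psi(U)\doteq\omega_1e^{\kappa z}+\omega_2\big[e^{\kappa w}-e^{\kappa w_r}\big]_+.$$
Along the graph of $f$, the function $\varphi$ is constant for $h\le h_l$. For $h>h_l$ we have $dz/dh\ge2$ and $dw/dh=-\partial_kE_1$, so $\varphi$ increases with $h$ by (\ref{small}). In the same way, $\psi$ is nondecreasing along the graph of $g_r$.

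If $h_o\le h_m\le h_n$, then
$$d(U_l,U_r)=\varphi(U_m)-\omega_2e^{\kappa w_r}\le\varphi(U_n)-\omega_2e^{\kappa w_r}=d(U_l,U_o)+d(U_o,U_r).$$
If $h_n\le h_m\le h_o$, then $z_n=z_o$. Moreover $z_m\ge z_o$, because $z$ does not increase along the graph of $g_r$, which contains both $U_m$ and $U_o$. Therefore
\begin{align*}
d(U_l,U_r)&\le\omega_1\big[e^{\kappa z_o}-e^{\kappa z_l}\big]_++\psi(U_m)-\omega_1e^{\kappa z_o}\\
&\le d(U_l,U_o)+\psi(U_o)-\omega_1e^{\kappa z_o}~=~d(U_l,U_o)+d(U_o,U_r).
\end{align*}
This completes the proof.\endproof

\subsection{The triangle inequality}

From now on, constants may depend on $\kappa$ and $\theta$, hence still only on $p$ and $\K$.

\begin{proposition}\label{pD}
There is $c_*>0$ such that, for states in $\K_0$, the continuous function
\begin{equation}\label{D}
D_\omega(U_l,U_r)\doteq d_\omega(U_l,U_r)+c_*(u_r-u_l)
\end{equation}
has the following properties.
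\begin{itemize}
\item[(i)] $D_\omega(U_l,U_r)\le D_\omega(U_l,U_o)+D_\omega(U_o,U_r)$.
\item[(ii)] $C^{-1}|U_r-U_l|\le D_\omega(U_l,U_r)\le C\max\{\omega_1,\omega_2\}\,|U_r-U_l|$.
\item[(iii)] For every $\Omega\ge1$ there is $L_\Omega$ such that $D_\omega\le e^{L_\Omega|\omega-\omega'|}D_{\omega'}$ for all $\omega,\omega'\in[1,\Omega]^2$.
\end{itemize}
\end{proposition}

{\bf Proof.} {\bf 1.} Let $M$ and $N$ be the middle states for the data $(U_l,U_o)$ and $(U_o,U_r)$. Applying Lemma~\ref{lsame} twice and then Lemma~\ref{lcross}, we obtain
\begin{align*}
d(U_l,U_r)&\le d(U_l,M)+d(M,N)+d(N,U_r)\\
&\le d(U_l,M)+d(M,U_o)+d(U_o,N)+d(N,U_r)=d(U_l,U_o)+d(U_o,U_r).
\end{align*}
The last term in (\ref{D}) is additive, so (i) follows.

{\bf 2.} The upper bound in (ii) follows from (\ref{mid}). Set $\alpha=h_m-h_l$, $\beta=h_m-h_r$. By (\ref{zw}), (\ref{RP}) and (\ref{E1}),
$$d(U_l,U_r)\ge C^{-1}(\alpha_++\beta_+),\qquad u_r-u_l\ge|\alpha|+|\beta|-C(\alpha_++\beta_+).$$
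For $c_*$ small this gives $D_\omega\ge c_*(|\alpha|+|\beta|)$. Since $|U_r-U_l|\le C(|\alpha|+|\beta|)$, the lower bound is proved.

{\bf 3.} The levels (\ref{del}) are Lipschitz on $[1,\Omega]^2$. By (\ref{E4}), (\ref{RP}) and (\ref{mid}), replacing $\omega$ with $\omega'$ changes $U_m$ by at most $C_\Omega|\omega-\omega'|\,|U_r-U_l|$. The change in $D_\omega$ satisfies a bound of the same form. Together with (ii), this yields (iii).\endproof

\section{A BV estimate and a necessary condition for blow-up}

\subsection{The class of solutions}

Let $U$ be an entropy weak solution of (\ref{ps}) on $[0,T[\,\times\R$, with values in $\K$. We assume that $t\mapsto U(t,\cdot)$ is continuous in $L^1_{loc}$ and that each $U(t,\cdot)$ is right continuous with bounded variation.

Call $s_i(t,x)$ the strength of the $i$-shock in the solution of the Riemann problem with data $U(t,x-)$, $U(t,x+)$, setting $s_i=0$ if there is no such shock. For $Q=(t,x)$ define
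$$\sigma_i(Q)\doteq\limsup_{Q'\to Q}s_i(Q'),\qquad
\Lambda_i(Q)\doteq\Big[\liminf_{Q'\to Q}\lambda_i(U(Q')),~\limsup_{Q'\to Q}\lambda_i(U(Q'))\Big],$$
where $Q'=Q$ is allowed. Thus $\sigma_i$ is the upper semicontinuous envelope of $s_i$. An {\it $i$-characteristic} is a Lipschitz curve $x=\xi(t)$ such that $\dot\xi(t)\in\Lambda_i(t,\xi(t))$ for a.e.\ $t$.

We call $U$ a {\it BV solution} if it is generated by front tracking, locally in time. This means that for every $\tau\in[0,T[$ and $\eta>0$ there exist $\tau'>\tau$ and piecewise constant functions $U_\nu$ on $[\tau,\tau']\times\R$, each with finitely many fronts, such that:
\begin{itemize}
\item[{\bf (F1)}] $U_\nu(t,\cdot)\to U(t,\cdot)$ in $L^1_{loc}$ for every $t\in[\tau,\tau']$. Initially $U_\nu(\tau,x)=U(\tau,x_j^\nu)$ for $x\in[x_j^\nu,x_{j+1}^\nu[$, where the mesh of the partitions $\{x_j^\nu\}$ tends to zero on bounded sets.
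\item[{\bf (F2)}] The Riemann problems at time $\tau$ and at interaction points are solved exactly, except that rarefactions are replaced by jumps along the rarefaction curves.
\item[{\bf (F3)}] The values of $U_\nu$ lie within distance $\eta$ of $\K$. For each point $(t,x)$ on an $i$-front there is $x'$, with $|x'-x|\le\eta$, such that the speed of the front is within $\eta$ of $\Lambda_i(\tau,x')$ and, if the front is a shock, its strength is at most $s_i(\tau,x')+\eta$.
\end{itemize}
These conditions describe the usual local construction for large BV data \cite{Sc,BC,Lw}. Near each point, $U(\tau,\cdot)$ is a small BV perturbation of Riemann data, and (F3) says that for a short time the approximations stay close to the corresponding Riemann solution. No uniformity of $\tau'-\tau$ is required. Non-physical fronts may also be allowed; see Remark~\ref{rem:np}.

\subsection{Statement of the results}

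A {\it reflection chain} consists of points $P_1,\dots,P_n$ and of alternating indices $i_1,\dots,i_n\in\{1,2\}$, together with arcs of $i_{k+1}$-characteristics leading forward in time from $P_k$ to $P_{k+1}$. Arcs reduced to a point are allowed. One should think of a wave that reaches an $i_k$-shock at $P_k$ and is reflected into the other family. Setting $\delta_0\doteq\theta/2$, we define the {\it gain} of the chain as
\begin{equation}\label{gain}
\prod_{k=1}^n\Big(\frac{\sigma_{i_k}(P_k)}{\delta_0}\Big)^2.
\end{equation}
The empty chain has gain $1$. For a set $S\subset[0,T[\,\times\R$, let $\G(S)\in[1,+\infty]$ be the supremum of the gains of all chains contained in $S$.

Set $\hat\lambda\doteq1+\max_\K c$. Given $0\le t_0<t_1<T$ and $x_1<x_2$, consider the intervals and the trapezoid
\begin{equation}\label{Gam}
I(t)\doteq\,\big]x_1+\hat\lambda(t-t_0),~x_2-\hat\lambda(t-t_0)\big[\,,\qquad
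\Gamma\doteq\big\{(t,x);~t\in[t_0,t_1],~x\in\overline{I(t)}\big\},
\end{equation}
assuming that $I(t_1)$ is nonempty.

\begin{theorem}\label{t1}
Let $p$ satisfy (\ref{pp}), and let $\K$ be a compact set of states away from vacuum. There are constants $\delta_0,C_0>0$, depending only on $p$ and $\K$, such that every BV solution with values in $\K$ satisfies
\begin{equation}\label{main}
\TV\{U(t_1,\cdot);\,I(t_1)\}~\le~C_0\,\G(\Gamma)\cdot\TV\{U(t_0,\cdot);\,I(t_0)\}
\end{equation}
on every trapezoid (\ref{Gam}) for which $\G(\Gamma)<\infty$.
\end{theorem}

Let $\bar\sigma\ge\delta_0$ be an upper bound for the strengths of all shocks in Riemann problems with data in $\K$, and set
\begin{equation}\label{dN}
\delta^{(N)}\doteq\delta_0\,(\delta_0/\bar\sigma)^{N-1}.
\end{equation}

\begin{corollary}\label{c1}
Let $U$ be a BV solution on $[0,T[$, with $T\le+\infty$ and with values in $\K$. Assume that, for one of the two families, all shocks have strength at most $\delta^{(2)}$. Then
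$$\TV\{U(t,\cdot)\}\le C_0(\bar\sigma/\delta_0)^2\,\TV\{U(0,\cdot)\}\qquad\hbox{for all }t\in[0,T[\,.$$
\end{corollary}

We say that $(T,\bar x)$ is a {\it blow-up point} if
$$\limsup_{t\to T-}\TV\{U(t,\cdot);\,[\bar x-r,\bar x+r]\}=+\infty\qquad\hbox{for every }r>0.$$
If the total variation on $\R$ blows up at a finite time $T$, such a point exists. Indeed, Glimm's estimates keep the variation small outside a bounded interval, and one concludes by compactness \cite[Sections 6 and 8]{BCZ}.

\begin{theorem}\label{t2}
Let $(T,\bar x)$ be a blow-up point of a BV solution with values in $\K$. Let $W$ be the intersection of any neighborhood of this point with $[0,T[\,\times\R$. Then $\G(W)=+\infty$. Consequently, for all $M,N\ge1$, the set $W$ contains a reflection chain with $M$ disjoint blocks of $N$ consecutive points, at all of which
$$\sigma_{i_k}(P_k)\ge\delta^{(N)}.$$
In particular, with the fixed threshold $\delta^{(2)}$, there are chains in $W$ that pass arbitrarily many times directly from a large shock of one family to a large shock of the other.
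\end{theorem}

\begin{remark}\label{rem:BCZ}{\rm
Since 1-characteristics move to the left and 2-characteristics to the right, in a block of two points the one with index $2$ never lies to the left of the one with index $1$. Hence, at a blow-up point, $W$ contains points with $\sigma_i\ge\delta^{(2)}$ for both $i=1,2$. Moreover, it contains either a point with $\sigma_1\ge\delta^{(2)}$ and $x\le\bar x$, or a point with $\sigma_2\ge\delta^{(2)}$ and $x\ge\bar x$.

This implies Theorem~6.1 in \cite{BCZ}. Indeed, suppose that near $(T,\bar x)$ the shocks of strength at least $\delta^{(2)}/2$ form finitely many curves. Shrinking $W$, we can assume that all of them end at $(T,\bar x)$. For $t<T$ the 1-shocks then lie in $\{x>\bar x\}$ and the 2-shocks in $\{x<\bar x\}$, which contradicts the above alternative.}
\end{remark}

\section{Construction of the weights}

The front tracking approximations have slightly different speeds and strengths from the solution $U$. We therefore need weights that tolerate small errors. Let $B_\ve(Q)$ be the set of points of $[0,T[\,\times\R$ at distance $\le\ve$ from $Q$. Define
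$$\sigma_i^\ve(Q)\doteq\ve+\sup_{B_\ve(Q)}\sigma_i,$$
and let $\Lambda_i^\ve(Q)$ be the closed $\ve$-neighborhood of the convex hull of $\bigcup_{Q'\in B_\ve(Q)}\Lambda_i(Q')$.

\begin{lemma}\label{lw}
Assume that $\G\doteq\G(\Gamma)<\infty$. Then there exist $\ve>0$ and a Lipschitz map $\omega=(\omega_1,\omega_2):\Gamma\to[1,\G]^2$ such that, for $i=1,2$:
\begin{itemize}
\item[(i)] $\omega_i$ is nonincreasing in time along every Lipschitz curve in $\Gamma$ with $\dot\xi\in\Lambda_i^\ve(t,\xi)$ a.e.;
\item[(ii)] $\sigma_i^\ve(Q)\le\delta_i(\omega(Q))$ for all $Q\in\Gamma$.
\end{itemize}
\end{lemma}

{\bf Proof.} {\bf 1.} Let $\Gamma^\ve$ be the closed $\ve$-neighborhood of $\Gamma$ in $\R^2$. Call {\it $i$-arc} a Lipschitz curve in $\Gamma^\ve$ satisfying $\dot\xi\in\Lambda_i^{2\ve}(t,\xi)$ a.e. An {\it $\ve$-chain} is defined like a reflection chain, with $i$-arcs in place of $i$-characteristics. Its gain is
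$$\prod_k\big(\sigma_{i_k}^{2\ve}(P_k)/\theta\big)^2.$$
Let $g_n(\ve)$ be the supremum of the gains of $\ve$-chains with $n$ points. We claim that, for each fixed $n$,
\begin{equation}\label{gn}
\limsup_{\ve\to0}g_n(\ve)\le4^{-n}\G.
\end{equation}
Take any sequence of $\ve$-chains with $n$ points and $\ve\to0$. Along a subsequence, the indices are constant, the points converge in $\Gamma$, and the arcs converge uniformly. The right endpoint of $\Lambda_i$ is upper semicontinuous and the left one is lower semicontinuous. By Fatou's lemma, the limit of a sequence of $i$-arcs is therefore an $i$-characteristic, and the limit configuration is a reflection chain in $\Gamma$. Since $\sigma_i$ is upper semicontinuous and $\theta=2\delta_0$, (\ref{gn}) follows.

{\bf 2.} Choose $N$ with $4^{-N}\G<1$. By (\ref{gn}) we can fix $\ve>0$ so that $g_N(\ve)\le1$, and $g_n(\ve)\le\G$ for $1\le n<N$. Splitting a chain into two parts shows that $g_{n+n'}\le g_ng_{n'}$. Hence every $\ve$-chain has gain at most $\G$.

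{\bf 3.} For $Q\in\Gamma^\ve$, consider all $\ve$-chains with $i_1=i$ whose first point can be reached from $Q$ along a forward $i$-arc. Let $\omega_i^0(Q)$ be the supremum of $1$ and of their gains. Then $1\le\omega_i^0\le\G$, and $\omega_i^0$ is nonincreasing along $i$-arcs. If $j\ne i$, we can add the point $Q$, with index $i$, at the beginning of any chain considered in the definition of $\omega_j^0(Q)$, or of the empty chain. This gives
\begin{equation}\label{dp}
\omega_i^0(Q)\ge\big(\sigma_i^{2\ve}(Q)/\theta\big)^2\,\omega_j^0(Q).
\end{equation}

{\bf 4.} For $Q\in\Gamma$ define
$$\omega_i(Q)\doteq\sup_{Q'\in\Gamma^\ve}\Big[1-\frac{|Q'-Q|}{\ve}\Big]_+\omega_i^0(Q')=\sup_{|y|\le\ve}\Big(1-\frac{|y|}{\ve}\Big)\omega_i^0(Q+y).$$
This function takes values in $[1,\G]$ and has Lipschitz constant at most $\G/\ve$. If a curve as in (i) is translated by a vector $y$ with $|y|\le\ve$, it becomes an $i$-arc. This proves (i). Moreover $\sigma_i^{2\ve}(Q+y)\ge\sigma_i^\ve(Q)$, so (\ref{dp}) implies
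$$\omega_i(Q)\ge\big(\sigma_i^\ve(Q)/\theta\big)^2\omega_j(Q).$$
By (\ref{del}), this is (ii).\endproof

\section{Proof of the main theorems}

{\bf Proof of Theorem~\ref{t1}.} {\bf 1.} Let $\ve$ and $\omega$ be given by Lemma~\ref{lw}, and write $D_Q\doteq D_{\omega(Q)}$. By Proposition~\ref{pD}(iii) there is $L$ such that
\begin{equation}\label{DL}
D_Q\le e^{L|Q-Q'|}D_{Q'}\qquad\hbox{for all }Q,Q'\in\Gamma.
\end{equation}
For $t\in[t_0,t_1]$ define
\begin{equation}\label{F}
\F(t)\doteq\sup\sum_{j=1}^n e^{-L(y_j-y_{j-1})}\,D_{(t,y_j)}\big(U(t,y_{j-1}),U(t,y_j)\big),
\end{equation}
where the supremum is over all finite sequences $y_0<\dots<y_n$ in $I(t)$. By right continuity, its value is unchanged if the points $y_j$ are restricted to a dense set. Proposition~\ref{pD}(ii), applied with fine partitions for the lower bound, gives
\begin{equation}\label{FTV}
C^{-1}\,\TV\{U(t,\cdot);I(t)\}\le\F(t)\le C\,\G\cdot\TV\{U(t,\cdot);I(t)\}.
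\end{equation}
Here $C$ does not depend on $L$. It thus suffices to prove that $\F(t_1)\le\F(t_0)$.

If $t_\nu\uparrow t$, then $I(t_\nu)\supset I(t)$ and, along a subsequence, $U(t_\nu,\cdot)\to U(t,\cdot)$ a.e. Each sum in (\ref{F}) depends continuously on $t$ and on the values of $U$ involved. Hence
\begin{equation}\label{lsc}
\F(t)\le\liminf_{s\to t-}\F(s).
\end{equation}

{\bf 2.} Fix $\tau\in[t_0,t_1[$. Choose $0<\eta<\min\{1,\ve/2\}$ so that the $\eta$-neighborhood of $\K$ is contained in $\K_0$. Let $U_\nu$ be as in (F1)--(F3), where we can assume $\tau'\le\min\{t_1,\tau+\eta\}$. By (F3), at each of its points $Q\in\Gamma$ an $i$-front has speed in $\Lambda_i^\ve(Q)$. If it is a shock, its strength is at most
$$\sigma_i^\ve(Q)\le\delta_i(\omega(Q)).$$
Therefore every front is also a wave for the truncated curves associated with $\omega(Q)$.

For a small $\rho>0$, let $I_\rho(t)$ be the open interval obtained from $I(t)$ by moving both endpoints inward by $\rho$. Define
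$$\Phi_\nu(t)\doteq\sum_\alpha D_{(t,x_\alpha(t))}(U_\alpha^-,U_\alpha^+).$$
The sum ranges over the fronts of $U_\nu$ with position $x_\alpha(t)\in I_\rho(t)$, and $U_\alpha^\mp$ are their left and right states. We claim that $\Phi_\nu$ is nonincreasing on $]\tau,\tau']$, interaction times being disregarded.
\begin{itemize}
\item Between interactions, the term corresponding to an $i$-front has the form $a\,\omega_i(t,x_\alpha(t))+b$, with $a\ge0$ and $b$ constant. It does not increase, by Lemma~\ref{lw}(i).
\item Consider an interaction at a point $Q$, with outer states $U_l,U_r$. The outgoing fronts give the exact solution of the Riemann problem, which is also the truncated one. Splitting a rarefaction does not change its contribution. Hence the outgoing terms add up to $D_Q(U_l,U_r)$. By Proposition~\ref{pD}(i), this does not exceed the sum of the incoming terms.
\item All speeds are smaller than $\hat\lambda$ in absolute value, so no front enters $I_\rho(t)$. When a front leaves, a nonnegative term is removed.
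\end{itemize}
This proves the claim.

{\bf 3.} Let $\Delta_\nu$ be the mesh of the partition $\{x_j^\nu\}$ on a bounded interval containing $\overline{I(\tau)}$ in its interior. For large $\nu$ we have $\Delta_\nu<\rho$. The fronts counted in $\Phi_\nu(\tau+)$ then issue from jumps between sample points lying in $I(\tau)$. As in step~2, the fronts issuing from $x_j^\nu$ contribute
$$D_{(\tau,x_j^\nu)}\big(U(\tau,x_{j-1}^\nu),U(\tau,x_j^\nu)\big).$$
Therefore
\begin{equation}\label{init}
\Phi_\nu(\tau+)\le e^{L\Delta_\nu}\F(\tau).
\end{equation}

Now fix $t\in\,]\tau,\tau']$. Along a subsequence, $U_\nu(t,\cdot)\to U(t,\cdot)$ a.e. Take points $y_0<\dots<y_n$ in $I(t)$ where this convergence holds and where all the $U_\nu(t,\cdot)$ are continuous. Choose $\rho$ so that they lie in $I_\rho(t)$. By the triangle inequality and (\ref{DL}),
$$e^{-L(y_j-y_{j-1})}D_{(t,y_j)}\big(U_\nu(t,y_{j-1}),U_\nu(t,y_j)\big)\le\sum_{y_{j-1}<x_\alpha(t)<y_j}D_{(t,x_\alpha(t))}(U_\alpha^-,U_\alpha^+).$$
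If $t$ is an interaction time, the sum is taken over the incoming fronts. We add over $j$, use step~2 and (\ref{init}), and let $\nu\to\infty$. Taking the supremum over the points $y_j$, we obtain
\begin{equation}\label{loc}
\F(t)\le\F(\tau)\qquad\hbox{for all }t\in[\tau,\tau'].
\end{equation}

{\bf 4.} Let $t^*$ be the supremum of the times $t\in[t_0,t_1]$ for which $\F(t)\le\F(t_0)$. By (\ref{lsc}), $\F(t^*)\le\F(t_0)$. If $t^*<t_1$, then (\ref{loc}) with $\tau=t^*$ contradicts the definition of $t^*$. Hence $t^*=t_1$, and (\ref{main}) follows from (\ref{FTV}).\endproof

\v
{\bf Proof of Corollary~\ref{c1}.} Two consecutive points of a chain have different indices, so the product of their strengths is at most $\delta^{(2)}\bar\sigma=\delta_0^2$. Grouping the points in pairs, with at most one left over, we find $\G(\Gamma)\le(\bar\sigma/\delta_0)^2$ for every trapezoid. It remains to apply (\ref{main}) with $t_0=0$, $t_1=t$, letting $x_1\to-\infty$ and $x_2\to+\infty$.\endproof

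\v
{\bf Proof of Theorem~\ref{t2}.} For $r>0$ small, take
$$t_0=T-r,\qquad x_1=\bar x-(1+\hat\lambda)r,\qquad x_2=\bar x+(1+\hat\lambda)r.$$
For every $t_1\in\,]t_0,T[$ the trapezoid (\ref{Gam}) is contained in $W$, and $I(t_1)\supset[\bar x-r,\bar x+r]$. If $\G(W)$ were finite, (\ref{main}) would bound the variation on this interval uniformly as $t_1\to T-$, contrary to the assumption. Hence $\G(W)=+\infty$.

Next, divide a chain into consecutive blocks of $N$ points, with fewer than $N$ points left over. If a block contains a point of strength $<\delta^{(N)}$, then by (\ref{dN}) its gain is at most $1$. The gain of any block, and that of the remainder, is at most $(\bar\sigma/\delta_0)^{2N}$. Therefore a chain with gain greater than $(\bar\sigma/\delta_0)^{2NM}$ contains at least $M$ blocks in which all strengths are $\ge\delta^{(N)}$.\endproof

\begin{remark}\label{rem:np}{\rm
The proof is unchanged if (F2) is relaxed to allow the simplified Riemann solver of \cite[Chapter 7]{B}, with the usual bounds on non-physical fronts. Let $\Phi_\nu$ count physical fronts only. A simplified interaction increases it by at most a constant times the strength of the non-physical front that is created. A crossing between a physical and a non-physical front increases it by at most a constant times the product of their strengths. The sum of these errors tends to zero, as does the total strength of non-physical fronts. This only adds a term $o(1)$ in step~3.}
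\end{remark}

\end{document}
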